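# On the probability that a polynomial system over a small finite field is ill-posed

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove Bertini's smoothness theorem over a fixed finite field for forms of fixed degree in a growing number of variables. For every $q$ and every $d\ge3$, the proportion of smooth hypersurfaces of degree $d$ in $\mathbb P^n$ over $\mathbb F_q$ tends to $\prod_{i\ge1}(1-q^{-i})$ as $n\to\infty$. More generally, we find the asymptotic probability that $k\le n+1$ random forms of degrees at least $3$ define a smooth complete intersection. For equal degrees, a system is singular with probability at most $c/q$, where $c$ is an absolute constant, although the discriminant has exponential degree. As an application, the $p$-adic precision needed for the approximate zeros of a random integer system is independent of the degree and of the number of variables.

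## Contents

1. Introduction
2. Basic notions and notations
3. Two sieves
4. Subspaces with a small square
5. Proofs of the main theorems
6. Application: the $p$-adic precision of approximate zeros

## 1 Introduction

In [6], D. Castro, J. L. Montaña, L. M. Pardo and J. San Martín asked whether the discrete data that a computer can receive avoid the ill-posed inputs as well as continuous data do. For polynomial systems with $N$ coefficients, they proved this for the condition number of Shub and Smale once the bit length is of order $N^2\log N$. Their proof compares a count of lattice points with a volume. The error is controlled by bounds of Bézout type, which is why the inputs must be long. For matrices that restriction has since disappeared, and sharp results are known even for entries $\pm1$ (cf. [10], [14]).

An integer system also has a condition number at each prime $p$ (cf. [5]). Its zeros are all perfectly conditioned when the reduction modulo $p$ lies outside the discriminant variety. Such primes are the ones that modular solvers need (cf. [8]). The question then becomes: *what proportion of the systems over a finite field $\mathbb F_q$ is ill-posed?*

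The answer is known in two regimes.

- If $q$ exceeds the degree of the discriminant, the Schwartz–Zippel bound applies. That degree is $(n+1)(d-1)^n$ for one form of degree $d$ in $n+1$ variables (cf. [3] for systems).
- If $q$ and $n$ are fixed and the degrees tend to infinity, the answer is B. Poonen's Bertini theorem [16], extended to complete intersections by A. Bucur and K. Kedlaya [4]. Their sieve needs degrees that are large compared with $n$.

Neither regime contains the usual setting of complexity theory: a small field, small degrees and many variables. As far as we know, it was open even whether a positive proportion of the cubic forms over $\mathbb F_2$ is smooth. We settle this regime for all degrees at least $3$.

### 1.1 The case of one equation

**Theorem 1 (Main Theorem for hypersurfaces)** *Let $q$ be a prime power and let $d\ge3$. The proportion of forms of degree $d$ in $\mathbb F_q[X_0,\dots,X_n]$ that define a smooth hypersurface tends, as $n\to\infty$, to*
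$$\prod_{i\ge1}(1-q^{-i}).$$

For instance, a cubic form over $\mathbb F_2$ in many variables is smooth with probability close to $0.2888$.

### 1.2 The case of systems

Let $\mathbb K$ be the algebraic closure of $\mathbb F_q$. Let $1\le k\le n+1$, and let $F=(f_1,\dots,f_k)$ consist of independent uniformly random forms of degrees $d_1,\dots,d_k$ in $\mathbb F_q[X_0,\dots,X_n]$. Put $D:=\max d_i$ and
$$\mathrm{Sing}(F):=\{x\in\mathbb P^n(\mathbb K): F(x)=0,\ \operatorname{rank}DF(x)<k\}.$$
This set is empty exactly when $F$ defines a smooth variety of codimension $k$. For $k=n$, this means that $F$ has $d_1\cdots d_n$ zeros, all simple. For $k=n+1$, it means that the resultant is not zero.

For a closed point $x$ of $\mathbb P^n$ with residue field $\mathbb F_Q$, put
$$\theta_x:=Q^{-k}\Big(1-\prod_{j=0}^{k-1}(1-Q^{j-n})\Big).$$
This is the local factor of [4]: the probability that $k$ independent uniform first-order jets at $x$ have value zero and dependent gradients.

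**Theorem 2 (Main Theorem for systems)** *There are absolute constants $n_0,c_1$ with the following property. Let $q$ be a prime power, $n\ge n_0$, $1\le k\le n+1$ and $3\le d_i\le2^{n^{1/5}}$. Then*
$$\Big|\Pr[\mathrm{Sing}(F)=\emptyset]-\prod_x(1-\theta_x)\Big|\le c_1\,q^{-n^{1/5}},$$
*where $x$ runs over the closed points of $\mathbb P^n$.*

For $k=1$ and for $k=n+1$, the product equals $\prod_{i=1}^{n+1}(1-q^{-i})$. For square systems ($k=n$) it tends to
$$\exp\Big(-\sum_{e\ge1}\frac{1-\prod_{j\ge1}(1-q^{-ej})}{e\,(1-q^{-e})}\Big),\tag{1}$$
which is about $0.180$ when $q=2$.

The difficulty is that a singular point may have exponential degree over $\mathbb F_q$. Theorem 2 rests on the following technical statement, which shows that this rarely happens.

**Theorem 3** *Under the assumptions of Theorem 2, for every integer $e_0\ge0$, the probability that $\mathrm{Sing}(F)$ contains a point of degree greater than $e_0$ is at most*
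$$\frac{5}{q-1}\,q^{-e_0}+q^{-n/2}.$$

For equal degrees we obtain a bound in which the degree of the discriminant no longer appears.

**Theorem 4** *There is an absolute constant $c_2$ such that, for all $q$, all $n$, all $1\le k\le n+1$ and $d_1=\dots=d_k\ge3$,*
$$\Pr[\mathrm{Sing}(F)\ne\emptyset]\le c_2/q.$$

### 1.3 An application

In [6], the precision needed for the approximate zeros of a random system is shown to be $O(n\log D+\log w)$ bits, with probability $1-2/w$. Here is a $p$-adic counterpart. Definitions are given in Section 6.

**Corollary 5** *Let $w>1$ and let $p\ge c_2w$ be a prime. Let $F$ consist of $n$ forms of degree $d\ge3$ in $n+1$ variables, whose $N$ coefficients are independent and uniform in $\{0,\dots,B-1\}$. Assume that $p\mid B$ or $B\ge wpN$. Then, with probability at least $1-2/w$, the system $F$ has $d^n$ simple zeros, and one $p$-adic digit gives an approximate zero for each of them.*

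Thus a prime of $\log_2w+O(1)$ bits suffices, whatever $n$ and $d$ may be.

### 1.4 Additional comments

The division of points according to their degree comes from Poonen [16], as does the successive cutting of components in Subsection 3.2. His treatment of points of high degree uses $p$-th powers to make the partial derivatives independent, which requires large degree. We replace it by a count in which a linear condition is imposed at many Frobenius conjugates at once (Subsection 3.1). Determinants of this kind go back to Moore, and to Stöhr and Voloch [17].

That count misses the points in special position. We control them through the square of the space spanned by their coordinates, in the spirit of Green's enumeration of sets with small sumset [9]. Lemma 7 is a variant of the linear Kneser theorem of [13] (cf. also [1], [2]), and Lemma 8 is a small-field variant of an argument of Flanders [7]. Both are proved here.

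We do not treat systems containing quadrics. Some restriction is needed there: for one quadric and odd $q$, the limit in Theorem 1 is $\prod_{i\ge1}(1-q^{1-2i})$ instead (cf. [15]). The constants are not optimized. Our results concern the finite places, and give no new bound for the archimedean condition number.

Section 2 collects the basic facts. Section 3 contains two sieves, and Section 4 counts the special points. The theorems are proved in Section 5 and the corollary in Section 6.

## 2 Basic notions and notations

### 2.1 Points and jets

Dimensions of vector spaces are taken over $\mathbb F_q$ unless another field is named. If $T,U$ are subspaces of an algebra, $TU$ is the span of the products $tu$.

We assign each projective point to the affine chart of its first nonzero coordinate. After renumbering, it is written $x=(1,x_1,\dots,x_n)$, and $f_i$ becomes a uniform polynomial of degree at most $d_i$ in $X_1,\dots,X_n$. By Euler's identity, $x\in\mathrm{Sing}(F)$ if and only if $F(x)=0$ and the gradients $\nabla f_i(x)\in\mathbb K^n$ are linearly dependent. We put
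$$W_j:=\langle1,x_1,\dots,x_j\rangle,\qquad W:=W_n,\qquad L:=\mathbb F_q(x_1,\dots,x_n),$$
$$r:=\dim W,\qquad h:=\dim W^2,\qquad e:=\dim L.$$
The value at $x$ of a uniform polynomial of degree at most $j$ is uniform in $W^j$.

The *jet* of $f$ at $x$ is $(f(x),\nabla f(x))$. The jets of the polynomials of degree at most $3$ over $\mathbb F_q$ form a subspace of $L^{n+1}$. We call its codimension the *defect* $\operatorname{def}(x)$.

We call $x$ *$a$-free in degree $d$* if polynomials of degree at most $d$ over $\mathbb K$ can have arbitrary jets at $x,x^q,\dots,x^{q^{a-1}}$. Here powers are taken coordinatewise. We say *$a$-free* when $d=3$. Since $L\otimes\mathbb K\cong\mathbb K^e$, we have $\operatorname{def}(x)=0$ if and only if $x$ is $e$-free.

We have $\theta_x\le2Q^{-n-1}$ and $\#\mathbb P^n(\mathbb F_Q)\le2Q^n$. Summing over closed points gives
$$\sum_{\deg x=e}\theta_x\le\frac{4q^{-e}}e,\qquad\sum_x\theta_x\le\frac6q.\tag{2}$$

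The following parameters are used throughout:
$$H:=n^{5/4},\qquad\sigma:=\lceil\sqrt H\rceil,\qquad\nu:=\lfloor n/30\rfloor,\qquad b:=\lfloor\nu/100\rfloor.$$
Whenever they appear, $n$ is assumed large. The symbols $O$, $o$ and $\Omega$ refer to $n\to\infty$ and are uniform in all other parameters, including $q$.

### 2.2 The size of a set

Fix an integer $\Gamma\ge2$. The *weight* of an irreducible closed variety $Y\subseteq\mathbb K^m$ is $w(Y):=\deg(Y)\,\Gamma^{\dim Y}$. The *size* $\|\mathcal X\|$ of an arbitrary set $\mathcal X\subseteq\mathbb K^m$ is the least total weight of a finite family of irreducible varieties covering $\mathcal X$.

Size is monotone and subadditive, and it is at least $1$ on nonempty sets. Also $\|\mathcal X\times\mathbb K\|\le\Gamma\|\mathcal X\|$.

**Lemma 6** *The following properties hold.*

*i) If a polynomial $P$ of degree at most $\delta$ does not vanish identically on an irreducible $Y$, then $\|Y\cap\{P=0\}\|\le(\delta/\Gamma)\,w(Y)$. In particular, size is invariant under affine embeddings.*

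*ii) Let $\mathbb K^m$ be divided into finitely many classes. Assume that every irreducible $Y$ lies in a single class outside the zeros of some polynomial of degree at most $\Gamma/2$ which does not vanish identically on $Y$. Then $\sum_C\|\mathcal X\cap C\|\le2\|\mathcal X\|$, where $C$ runs over the classes.*

*iii) If $\deg u\le1$ and $\deg v\le2$, the graph of $v/u$ over $\mathcal X\setminus\{u=0\}$ has size at most $2\|\mathcal X\|$.*

*iv) If a variety of dimension at most $s$ in $\mathbb K^m$ is defined by polynomials of degree at most $\delta$, its size is at most $\delta^m\Gamma^s$.*

*Proof.–* Item i) is Bézout's inequality [11].

For ii), we show $\sum_C\|Y\cap C\|\le2w(Y)$ by induction on $\dim Y$. The complement of the hypersurface contributes at most $w(Y)$. By i) and induction, the rest contributes at most $2\cdot\frac12w(Y)$.

For iii), apply i) to $Y\times\mathbb K$ and the polynomial $uy-v$.

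For iv), the degrees of the irreducible components add up to at most $\delta^m$ (cf. [12]). ∎

### 2.3 Products of subspaces

From now on, $A$ denotes either $\mathbb K$ or an algebra $L[\varepsilon]$ with $L$ a finite extension of $\mathbb F_q$ and $\varepsilon^2=0$. Let $\pi$ be the identity in the first case and reduction modulo $\varepsilon$ in the second. An element $z$ is a unit if and only if $\pi z\neq0$. Since $\pi z$ is a power of $z$, every finite subalgebra $R$ contains the field $\pi R$.

**Lemma 7** *Let $T,U\subseteq A$ be finite-dimensional subspaces. Assume that $T$ contains a unit and that $1\in U$. If*
$$\dim TU<\dim T+\tfrac12\dim\pi U,$$
*then $TU$ is a module over the algebra generated by $U$.*

*Proof.–* Put $\beta:=\dim TU-\dim T$. Consider the pairs of subspaces $(T',U')$ such that
$$T\subseteq T',\quad1\in U'\subseteq U,\quad T'U'\subseteq TU,\quad\dim T'+\dim U'=\dim T+\dim U.$$
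Choose one with $\dim U'$ minimal. If $t\in T'$ is a unit, the Dyson transform $(T'+tU',\,U'\cap t^{-1}T')$ is another such pair. Hence $tU'\subseteq T'$. The units of $T'$ span $T'$, so $T'$ is a module over the algebra $R$ generated by $U'$.

As $T'\subseteq TU$, the codimension of $U'$ in $U$ is at most $\beta$. So the field $\pi R\subseteq R$ has dimension at least $\dim\pi U-\beta>\beta$.

Let $u\in U$. Since $T'+uT\subseteq TU$,
$$\dim(T'+uT')\le\dim TU+\dim(T'/T)=\dim T'+\beta.$$
Both $T'$ and $T'+uT'$ are vector spaces over $\pi R$, so they are equal. Thus $T'$ is stable under $U$, and $TU=T'$. ∎

**Lemma 8** *Let $\mathcal M$ be a vector space of linear maps $S\to S'$, all of rank at most $\rho$. There is a subspace $T\subseteq S$ of codimension at most $2\rho$ whose images under $\mathcal M$ span a space of dimension at most $2\rho$.*

*Proof.–* We use induction on $\rho$, and may assume that $\rho>0$ is the rank of some $t_0\in\mathcal M$. Choose bases in which $t_0=\operatorname{diag}(I_\rho,0)$.

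Let $t\in\mathcal M$ induce a map $\ker t_0\to\operatorname{coker}t_0$ of rank $\gamma$. Choose an invertible $\gamma\times\gamma$ submatrix of that block and border it with the first $\rho$ rows and columns. If $C$ is the resulting Schur complement, then
$$\gamma+\operatorname{rank}C\le\operatorname{rank}t\le\rho,\qquad\gamma+\operatorname{rank}(C+I_\rho)\le\operatorname{rank}(t+t_0)\le\rho.$$
Since $\operatorname{rank}C+\operatorname{rank}(C+I_\rho)\ge\rho$, we get $\gamma\le\rho/2$. Now apply the induction hypothesis to the induced maps $\ker t_0\to\operatorname{coker}t_0$. ∎

## 3 Two sieves

### 3.1 The Frobenius sieve

**Proposition 9** *Let $\varphi$ be an $s\times M$ matrix whose entries are polynomials over $\mathbb F_q$ in $m$ variables, of degree at most $\delta$, with $\delta\geq 1$. Let $\Phi(y)$ be the $as\times M$ matrix obtained by stacking $\varphi(y),\varphi(y^q),\dots,\varphi(y^{q^{a-1}})$. Call $y\in\mathbb K^m$ a witness for $v\in\mathbb F_q^M$ if $\varphi(y)v=0$ and $\operatorname{rank}\Phi(y)=as$. Then the proportion of vectors $v$ that have a witness is at most*
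$$(3s\delta)^m\,q^{-a(s-m)}.$$

*Proof.–* Since $v$ and $\varphi$ are defined over $\mathbb F_q$, a witness satisfies $\Phi(y)v=0$. The degrees of the rows of $\Phi$ add up to at most $E:=s\delta(q^a-1)/(q-1)$.

We first make an observation. Let $\psi=(P_1/\Delta,\dots,P_l/\Delta)$, where all these polynomials have degree at most $E$, and let $Y$ be irreducible of dimension $j$. Then $\psi$ takes at most $\deg(Y)(qE)^j$ values in $\mathbb F_q^l$ on $Y\setminus\{\Delta=0\}$. This is clear if $\psi$ is constant there. Otherwise some $P_i/\Delta$ is not constant. We cut $Y$ by the $q$ hypersurfaces $P_i=c\Delta$, $c\in\mathbb F_q$, and use induction on $j$.

We now prove, again by induction on $j$, that at most
$$\deg(Y)\,((q+1)E)^j\,q^{M-as}\tag{3}$$
vectors have a witness in $Y$. We may assume that some $as\times as$ minor $\Delta$ of $\Phi$ does not vanish identically on $Y$.

If $j>0$, the witnesses in $Y\cap\{\Delta=0\}$ account for at most $E\deg(Y)((q+1)E)^{j-1}q^{M-as}$ vectors. If $j=0$ there are no such witnesses.

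For the other witnesses, fix the $M-as$ coordinates of $v$ outside the columns of $\Delta$. By Cramer's rule, the remaining coordinates are given by a map $\psi(y)$ as above. So these witnesses account for at most $\deg(Y)(qE)^jq^{M-as}$ vectors. Adding the two bounds gives (3).

Finally, take $Y=\mathbb K^m$ and note that $(q+1)E\le3s\delta q^a$. ∎

**Corollary 10** *The probability that $\mathrm{Sing}(F)$ contains a point which is $a$-free in degree $\min_id_i$ is at most*
$$(n+1)\,k\,\big(3(n+k)D\big)^{n+k}q^{-a}.$$

*Proof.–* Fix a chart and an index $t\le k$. Let $y=(x,\lambda)$, where $\lambda\in\mathbb K^k$ and $\lambda_t=1$. The conditions $F(x)=0$ and $\sum_i\lambda_i\nabla f_i(x)=0$ are $s=n+k$ linear conditions on the coefficients of $F$. They depend on $m=s-1$ variables, with degree at most $D$. If $x$ is $a$-free in degree $\min_i d_i$, the jets of all the $f_i$ at the $a$ points can be prescribed freely, so $\Phi(y)$ has rank $as$. Apply Proposition 9. ∎

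### 3.2 The triangular sieve

**Proposition 11** *Let $n\geq2$, $\mathcal X\subseteq\mathbb K^n$ and $0\le\eta_1\le\dots\le\eta_n$. Assume that $\dim W_{j-1}^2\ge\eta_j$ for all $x\in\mathcal X$ and all $j$, and that $\Gamma\ge n(n+1)Dq^{\eta_n}$. Then*
$$\Pr[\mathcal X\cap\mathrm{Sing}(F)\ne\emptyset]\le6k\,\|\mathcal X\|\,q^{-(\eta_1+\dots+\eta_n)}.$$

*Proof.–* Let $P$ be a random polynomial of degree at most $(n+1)D$. Suppose that it vanishes at each given point of a set $\mathcal Y$ with probability at most $q^{-\eta}$, where $\eta\le\eta_n$. Every member of an optimal cover of $\mathcal Y$ meets $\mathcal Y$, so $P$ vanishes identically on it with probability at most $q^{-\eta}$. By Lemma 6 i),
$$\mathbb E\,\|\mathcal Y\cap\{P=0\}\|\le(1+1/n)\,q^{-\eta}\,\|\mathcal Y\|.\tag{4}$$

At a singular point there is a least $t\le k$ such that $\nabla f_1,\dots,\nabla f_t$ are dependent. Fix $t$. Reveal $f_1,\dots,f_{t-1}$ in turn, cutting $\mathcal X$ by each of them. Inequality (4) applies each time with $\eta=\eta_n$.

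Let $M(x)$ be the matrix with rows $\nabla f_1(x),\dots,\nabla f_{t-1}(x)$. Put the points where its rank is less than $t-1$ in one class, which we discard. Classify the other points by the set $J$ of columns of $M(x)$ that are not combinations of the columns to their right. Let $\Delta_J$ be the corresponding maximal minor. On an irreducible variety of generic rank $t-1$, the set $J$ keeps its generic value wherever the generic $\Delta_J$ is nonzero. So Lemma 6 ii) applies, and the total size at most doubles.

Fix a class $J$. If $\nabla f_t(x)$ lies in the row space of $M(x)$, then by Cramer's rule $x$ is a zero of
$$P_j:=\Delta_J\,\partial_jf_t-\sum_{l\in J,\ l>j}\Delta_{j,l}\,\partial_lf_t\qquad(j\notin J),$$
where the $\Delta_{j,l}$ are signed maximal minors of $M$. Write
$$f_t=f^*+\sum_{j=1}^nX_j\,Q_j(X_1,\dots,X_{j-1}),$$
where the $Q_j$ are independent uniform polynomials of degree at most $2$, and $f^*$ collects the other monomials.

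Reveal $f^*$ and then $Q_n,Q_{n-1},\dots,Q_1$. When $Q_j$ is about to be revealed, $P_j$ is $\Delta_JQ_j$ plus a known polynomial. As $\Delta_J$ does not vanish on the class, (4) applies to $P_j$ with $\eta=\eta_j$.

We have made $n$ cuts in all, and $|J|=t-1$. The expected total size of what remains is therefore at most
$$2(1+1/n)^n\,\|\mathcal X\|\,q^{-(\eta_1+\dots+\eta_n)}.$$
A nonempty set has size at least $1$. Summing over $t$ finishes the proof. ∎

## 4 Subspaces with a small square

### 4.1 Adding one element

For a finite-dimensional subspace $U\subseteq A$ and $y\in A$, put
$$U_y:=\{u\in U:yu\in U^2\},\qquad\mathcal A(U):=\{y\in A:\operatorname{codim}_UU_y\le\sigma\}.$$

**Lemma 12** *Let $U_0\subseteq U$ be a subspace with $\dim U_0\le3\sigma+1$ and $\dim\pi U_0>\sigma$. Put $S:=U^2$ and $g:=\dim S$.*

*i) Every $y\in\mathcal A(U)$ has the form $v/u$, with $v\in S$ and $u$ a unit in $U_0$. In particular, $\#\mathcal A(U)\le q^{g+3\sigma+1}$.*

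*ii) Assume also that $\dim\pi U>\sigma+16b$. Then either $\#\mathcal A(U)\le2q^{g-b+4\sigma+1}$, or there are a unit $u$ and a subalgebra $R$, with $\dim R\le g+4b$, such that the image of $U$ in $A/uR$ has dimension at most $\sigma$.*

*Proof.–* The space $U_y\cap U_0$ has codimension at most $\sigma$ in $U_0$, so it contains a unit. This proves i).

For $t\in A$, let $\operatorname{rk}(t)$ be the rank of the map $S\to A/S$ given by multiplication by $t$. This function is subadditive.

Suppose first that, for some $y\in\mathcal A(U)$ and some unit $u\in U_y$, we have $\operatorname{rk}\le2b$ on all of $V:=u^{-1}U_y$. Lemma 8 gives $T\subseteq S$ of codimension at most $4b$ with $\dim TV\le g+4b$. The space $T$ contains a unit, because $\dim\pi S\ge\dim\pi U>4b$. Moreover $1\in V$ and $\dim\pi V>16b$. By Lemma 7, $TV$ is a module over the algebra $R$ generated by $V$. It contains a unit, so $\dim R\le g+4b$. Since $U_y\subseteq uR$, the second alternative holds.

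Suppose now that this never happens. Fix a unit $u\in U_0$ and let $y\in\mathcal A(U)$ satisfy $u\in U_y$. Some $u_1\in U_y$ has $\operatorname{rk}(u_1/u)>2b$. Pairing $u'$ with $u_1-u'$, we see that at least half of the elements $u'\in U_y$ have $\operatorname{rk}(u'/u)>b$.

For such a $u'$, the element $yu\in S$ lies in the kernel of the map $S\to A/S$ defined by $u'/u$. That kernel has at most $q^{g-b}$ elements. Counting the pairs $(y,u')$ in two ways, we find that the number of these $y$ is at most
$$\frac{q^{\dim U}\,q^{g-b}}{\frac12\,q^{\dim U-\sigma}}=2q^{g-b+\sigma}.$$
Summing over $u\in U_0$ gives the first alternative. ∎

### 4.2 Counting tuples

We treat two cases together.

- If $A=L[\varepsilon]$, we assume $\dim L\le2H$, and the size of a set of tuples means its cardinality.
- If $A=\mathbb K$, size is as in Subsection 2.2.

In both cases we put $\Gamma:=q^{\lceil n^{13/10}\rceil}$. Appending an arbitrary entry multiplies the size by at most $\Gamma$.

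For $z=(z_0,\dots,z_m)\in A^{m+1}$ with $m\le n$, put $Z_i:=\langle z_0,\dots,z_i\rangle$ and $g_i:=\dim Z_i^2$. We call $(g_i)$ the *profile* of $z$. Only profiles bounded by $4H$ will occur, and there are $q^{o(n^2)}$ of them.

Let $\mathcal X$ be a set of tuples with a common profile, all satisfying $\dim\pi Z_{3\sigma}>\sigma$. Let $\mathcal X_i$ be the set of their truncations $(z_0,\dots,z_i)$. Call the step $i$ *regular* if $i>3\sigma$ and $g_i-g_{i-1}\le\sigma$. At most $7\sigma+1$ steps are not regular, and $\Gamma^{7\sigma+1}=q^{o(n^2)}$.

**Lemma 13** *At a regular step,*
$$\|\mathcal X_i\|\le4\,\|\mathcal X_{i-1}\|\max_{z\in\mathcal X}\#\mathcal A(Z_{i-1}).$$
*Consequently, for $0\le l\le m$,*
$$\|\mathcal X_m\|\le q^{g_l+\dots+g_{m-1}+o(n^2)}\,\|\mathcal X_l\|.\tag{5}$$

*Proof.–* At a regular step, $z_i\in\mathcal A(Z_{i-1})$. This proves the first claim when size is cardinality.

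Let $A=\mathbb K$. Call a quadratic form over $\mathbb F_q$ in $i$ variables *sparse* if it has at most $4H$ terms. Every element of $Z_{i-1}^2$ is the value of a sparse form. By Lemma 12 i), every element of $\mathcal A(Z_{i-1})$ is the value of a *formula* $v/u$, with $v$ sparse and $u$ a linear form over $\mathbb F_q$.

Consider the following test polynomials: all linear forms over $\mathbb F_q$, and all forms $u'v-uv'$ with $u,u'$ linear and $v,v'$ sparse. There are $q^{O(H\log n)}$ of them. Classify points according to which tests vanish. Lemma 6 ii) applies, using the product of the tests that do not vanish identically on $Y$.

For a point of $\mathcal X_{i-1}$, its class determines:

- which formulas are defined;
- which formulas have equal values;
- the codimension of $(Z_{i-1})_y$ in $Z_{i-1}$, for each formula $y=v/u$.

Hence one list of $\#\mathcal A(Z_{i-1})$ formulas enumerates $\mathcal A(Z_{i-1})$ at all points of $\mathcal X_{i-1}$ in the class. Items ii) and iii) of Lemma 6 give the first claim.

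Inequality (5) follows from Lemma 12 i), with $U_0=Z_{3\sigma}$, since $n\sigma=o(n^2)$. ∎

When $A=\mathbb K$, the exponent in (5) would only cancel the one in Proposition 11. The next statement provides the saving that we need.

**Proposition 14** *Let $\mathcal X$ be a set of tuples $(1,z_1,\dots,z_\nu)$ with a common profile bounded by $4H$. Assume that each of them satisfies:*

*a) $\dim\pi Z_i\ge i$ for all $i\le\nu$;*

*b) the algebra generated by $Z_{\lfloor\nu/4\rfloor}$ has dimension greater than $g_\nu+4b$.*

*Then*
$$\|\mathcal X\|\le q^{\,g_0+\dots+g_{\nu-1}-\nu^2/300}.$$

*Proof.–* Put $\mu:=\lfloor\nu/2\rfloor$. Call a tuple *flat* if there are a unit $u$ and a subalgebra $R$, with $\dim R\le g_\nu+4b$, such that the image of $Z_\mu$ in $A/uR$ has dimension at most $\sigma$.

*Tuples that are not flat.* At every regular step $i>\mu$ we have $\dim\pi Z_{i-1}\ge\mu>\sigma+16b$. The second alternative of Lemma 12 ii) would make the tuple flat. So the first one holds, and the step multiplies the size by at most $q^{g_{i-1}-b+O(\sigma)}$. There are $\nu/2-O(\sigma)$ such steps. Compared with (5), the exponent drops by $\nu^2/200-o(n^2)$.

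*Flat tuples.* Let $I$ be the set of indices $j\le\mu$ at which the image of $Z_j$ in $A/uR$ grows. Then $|I|\le\sigma$. For $j\le\mu$ outside $I$, subtract from $z_j$ a combination of the $z_i$ with $i\in I$ and $i<j$, so as to obtain $z'_j\in uR$. There are $q^{o(n^2)}$ choices for $I$ and for these combinations. We fix one.

Let $Z'_j$ be the span of the $z'_i$ with $i\le j$, and put $g'_j:=\dim(Z'_j)^2$ and $g'_{-1}:=0$. The space $Z'_j$ has codimension at most $\sigma$ in $Z_j$, so $\dim\pi Z'_j\ge j-\sigma$. In particular, (5) applies to the tuples $z'$ with a given profile.

The tuple $(z_0,\dots,z_\mu)$ is an invertible linear image of $z'$ together with $|I|$ further entries. For a given profile of $z'$, these tuples therefore have size at most
$$q^{\sum_{j\le\mu,\ j\notin I}g'_{j-1}+o(n^2)}.\tag{6}$$

Let $\nu/4\le j\le\mu$. If $Z_j\subseteq uR$, then $1\in uR$, so $uR=R$, contrary to b). Choose $y\in Z_j\setminus uR$. If $y'\in Z'_j$ is a unit, then $y'R=uR$, and hence $yy'\notin u^2R$. So the image of $yZ'_j$ in $A/u^2R$ has dimension at least $\dim\pi Z'_j$. On the other hand, $(Z'_j)^2\subseteq u^2R$. It follows that
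$$g_j\ge g'_j+j-\sigma.$$
For the other values of $j$ we have $g_j\ge g'_j$. Thus the exponent in (6) is at most
$$g_0+\dots+g_{\mu-1}-\tfrac3{32}\nu^2+o(n^2).$$
We sum over all choices and apply (5) to the steps after $\mu$.

In both cases the saving exceeds $\nu^2/300$ by $\Omega(n^2)$, and the proposition follows. ∎

### 4.3 The defect of points of moderate degree

Let $L=\mathbb F_{q^e}$ with $e\le2H$. Call $x\in L^n$ *full* if $W^3=L$ and $r>\min\{\nu,2e/3\}$.

**Proposition 15** *For every $e\le2H$,*
$$\sum_{x\ \mathrm{full}}\big(q^{\operatorname{def}(x)}-1\big)\le q^{en-n/20}.$$
*The part of this sum with $r>\nu$ is at most $q^{en-\Omega(n^2)}$.*

*Proof.–* By duality for the trace form, the sum counts the pairs $(x,m)$, with $x$ full and $0\ne m=(m_0,\dots,m_n)\in L^{n+1}$, such that
$$\operatorname{Tr}\Big(m_0f(x)+\sum_{i\ge1}m_i\,\partial_if(x)\Big)=0\quad\text{for all $f$ over $\mathbb F_q$ with }\deg f\le3.\tag{7}$$
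Since $W^3=L$, some $m_i$ with $i\ge1$ is nonzero.

Fix $m_0$, in one of $q^e$ ways. Put $A:=L[\varepsilon]$, $z_0:=1$, $z_i:=x_i+\varepsilon m_i$ and $Z:=Z_n$. The algebra generated by $Z$ contains $L$ and a nonzero element of $\varepsilon L$, so it equals $A$.

Define $\tau(\alpha+\varepsilon\beta):=\operatorname{Tr}(m_0\alpha+\beta)$. Every nonzero ideal of $A$ contains $\varepsilon L$, so the bilinear form $\tau(yy')$ is nondegenerate. Condition (7) says that $\tau(Z^3)=0$. In other words, $Z$ is orthogonal to $Z^2$.

*The case $r\le\nu$.* Here $r>2e/3$, so $e<n/20$. As $Z^2\ne A$, Lemma 7 gives $\dim Z^2\ge\dim Z+r/2$. Orthogonality gives $\dim Z+\dim Z^2\le2e$. Hence $\dim Z\le5e/6$. There are at most $q^{2e^2}$ choices for $Z$, and then at most $q^{5en/6}$ for the tuple $z$. The total is at most
$$q^{e+2e^2+5en/6}\le q^{en-e(n/15-1)}.$$

*The case $r>\nu$.* We reorder the coordinates, at the cost of a factor $n!$.

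1. First take at most $\log_2e$ coordinates, each of which enlarges the field generated by the previous $x_i$, until $L$ is reached.
2. Next take one with $m_i\ne0$, if there is none yet.
3. Then take coordinates that enlarge $\pi Z_i$, for as long as possible.

Now $\dim\pi Z_i\ge i$ for $i\le\nu$, and $Z_{\lfloor\nu/4\rfloor}$ generates $A$. We also fix the profile.

By orthogonality, $z_i$ has at most $q^{2e-g_{i-1}}$ possible values once the previous entries are known. At a regular step it also has at most $q^{g_{i-1}+O(\sigma)}$, and hence at most $q^{e+O(\sigma)}$. So any $l$ consecutive steps multiply the count by at most $q^{el+o(n^2)}$.

If $g_\nu\ge e+\nu/1000$, each step after $\nu$ has at most $q^{e-\nu/1000}$ choices. This saves $\Omega(n^2)$ in the exponent.

Otherwise $g_\nu+4b<2e$, because $e\ge r>\nu$. By Proposition 14, the first $\nu$ steps then have at most $q^{e\nu+\nu^2/1000-\nu^2/300}$ choices. This again saves $\Omega(n^2)$. ∎

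**Corollary 16** *Let $a:=\lfloor H/100\rfloor$. The points of $\mathbb K^n$ that are not $a$-free form a variety of dimension less than $n/4$, defined by polynomials of degree at most $3(n+1)q^a$.*

*Proof.–* The equations are the maximal minors of the matrix of jets, and they have the stated degree. Put $s:=\lfloor n/4\rfloor$.

We first find an $a$-free point in $\mathbb K^s$. Let $t$ generate $L=\mathbb F_{q^a}$, and put $l:=\lceil\sqrt a\rceil$. Consider the points of $L^s$ whose first $2l$ coordinates are $t^i$ and $t^{il}$, for $1\le i\le l$. They satisfy $W^2=L$. At least a quarter of them have $r>s/30$, and this gives $q^{as-o(s^2)}$ full points. Since $a\le2s^{5/4}$, Proposition 15 applies with $s$ in place of $n$. It shows that one of these points has defect zero. So the $a$-free points form a nonempty open subset of $\mathbb K^s$.

Next, if $(x_1,\dots,x_s)$ is $a$-free, then so is $(x_1,\dots,x_n)$. Indeed, polynomials of degree at most $2$ in $X_1,\dots,X_s$ take arbitrary values at the $a$ points, because the first derivatives of cubics do. A sum $\sum_{j>s}X_jQ_j(X_1,\dots,X_s)$ then realizes any prescribed values of $\partial_j$ for $j>s$. A cubic in $X_1,\dots,X_s$ corrects the rest of the jets.

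The same holds for any $s$ coordinates. An irreducible variety of dimension at least $s$ projects dominantly onto some $s$ coordinates, so it contains an $a$-free point. ∎

## 5 Proofs of the main theorems

### 5.1 Proof of Theorem 3

Put $a:=\lfloor H/100\rfloor$, and recall that $\log_2D\le n^{1/5}$. We cover $\mathbb P^n(\mathbb K)$ by five classes and bound the probability that each class meets $\mathrm{Sing}(F)$.

**Class 1: $r\le\nu$ and $h\ge3r/2$.** Here $r\ge2$. Fix $r$ and put $\eta:=\lceil3r/2\rceil$. The point lies in a linear subspace spanned by $r$ vectors over $\mathbb F_q$, and there are at most $q^{r(n+1)}$ such subspaces. The law of $F$ is invariant under $GL_{n+1}(\mathbb F_q)$. For each subspace we may therefore assume that $x=(1,x_1,\dots,x_{r-1},0,\dots,0)$.

Apply Proposition 11 with $\eta_j=\eta$ for $j\ge r$, with $\eta_j=0$ otherwise, and with $\Gamma=n(n+1)Dq^\eta$. The probability is at most
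$$6k\,q^{r(n+1)}\,\Gamma^{r-1}\,q^{-\eta(n+1-r)}\le q^{\,rn-\eta(n-2r)+o(rn)}\le q^{-(2/5-o(1))\,rn}.$$
The sum over $r\ge2$ is at most $q^{-2n/3}$.

**Class 2: $r>\nu$, $h\le H$ and $e\ge h+r/2$.** Reorder the coordinates as follows. First take coordinates each of which enlarges the field generated so far, until that field is $L$ or has degree greater than $2H$. This takes $O(\log n)$ steps. Then continue so that $1,x_1,\dots,x_\nu$ are linearly independent. The hypotheses of Proposition 14 now hold with $A=\mathbb K$.

Fix the chart, the ordering and the profile, and take $\Gamma$ as in Subsection 4.2. By Proposition 14 and (5), the corresponding points have size at most
$$q^{\,g_0+\dots+g_{n-1}-\nu^2/300+o(n^2)}.$$
Apply Proposition 11 with $\eta_j=g_{j-1}$ and sum over the $q^{o(n^2)}$ choices. The probability is at most $q^{-\Omega(n^2)}$.

**Class 3: $x$ is $a$-free.** By Corollary 10, the probability is at most $q^{-a+O(n^{6/5})}=q^{-\Omega(n^{5/4})}$.

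**Class 4: $h>H$ and $x$ is not $a$-free.** Choose a basis of $W^2$ consisting of monomials of degree at most $2$ in $x$. A random set of $\lfloor n/2\rfloor$ variables contains the variables of a given monomial with probability at least $1/5$. After reordering, we may therefore assume that
$$\dim W^2_{\lfloor n/2\rfloor}\ge\eta:=\lfloor H/5\rfloor.$$
Take $\Gamma=n(n+1)Dq^\eta$. By Corollary 16 and Lemma 6 iv), these points have size at most $(3(n+1)q^a)^n\,\Gamma^{n/4}$.

Apply Proposition 11 with $\eta_j=\eta$ for $j>\lfloor n/2\rfloor$ and $\eta_j=0$ otherwise. After summing over charts and orderings, the probability is at most
$$q^{\,an+\eta n/4-\eta n/2+o(nH)}=q^{-\Omega(nH)}.$$

Together, the first four classes meet $\mathrm{Sing}(F)$ with probability at most $q^{-n/2}$.

**Class 5: all other points.** These points are full. Indeed, if $r\le\nu$, then $h<3r/2$, and Lemma 7 gives $W^2=L$ and $e<3r/2$. If $r>\nu$, then $h\le H$ and $e<h+r/2\le2H$. In that case Lemma 7, applied to $W^2$ and $W$, gives $W^3=L$.

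Let $x$ be full, of degree $e$. If it is singular, then $\sum_i\lambda_i\nabla f_i(x)=0$ for one of the at most $2q^{e(k-1)}$ points $\lambda\in\mathbb P^{k-1}(L)$. Fix $\lambda$, and an index $t$ with $\lambda_t\ne0$. Each $f_i$ with $i\ne t$ vanishes at $x$ with probability $q^{-e}$. Given these polynomials, the jet of $f_t$ at $x$ is prescribed. Hence
$$\Pr[x\in\mathrm{Sing}(F)]\le2\,q^{\operatorname{def}(x)-e(n+1)}.$$
By Proposition 15, the sum over the full points of degree $e$ in all charts is at most
$$2q^{-e(n+1)}\big(2q^{en}+(n+1)q^{en-n/20}\big)\le5q^{-e}.$$
Summing over $e>e_0$ proves the theorem. ∎

### 5.2 Proof of Theorems 1 and 2

It remains to sieve the points of small degree. Let $I$ be a finite set of closed points, consisting of $E$ geometric points in all. Let $r$ be the dimension of the $\mathbb K$-vector space that these points span.

**Lemma 17** *If $r=E$, then $\Pr[I\subseteq\mathrm{Sing}(F)]=\prod_{x\in I}\theta_x$. If $r<E$, then*
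$$\Pr[I\subseteq\mathrm{Sing}(F)]\le q^{2E^2-(r+1)(n+1)}.$$

*Proof.–* Let $r=E$. Over $\mathbb K$ we may take the points to be coordinate points. For $d\ge3$, the monomials $X_i^{d-1}X_j$ are pairwise distinct, so forms of degree $d$ have arbitrary jets at these points. The jets of the $f_i$ at the points of $I$ are therefore independent and uniform. This gives the first claim.

Let $r<E$. After a change of coordinates over $\mathbb F_q$, the span is $\{X_r=\dots=X_n=0\}$. Let $R$ be the product of the residue fields of $I$, so that $R\otimes\mathbb K\cong\mathbb K^E$. Choose homogeneous coordinates for each point in its residue field. Let $V\subseteq R$ be the span of the $r$ coordinate functions, and put $h:=\dim V^2$.

The space $V\otimes\mathbb K$ contains a unit $u$, so $h\ge r$. If $h=r$, then $u^{-1}(V\otimes\mathbb K)$ would be a subalgebra separating the points. It would then equal $\mathbb K^E$, which is impossible. Thus $h\ge r+1$.

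The values of $f_i$, and of $\partial_jf_i$ for $j\ge r$, are independent. They are uniform in $V^{d_i}$ and $V^{d_i-1}$ respectively. All the $f_i$ vanish on $I$ with probability at most $q^{-hk}$.

If $I\subseteq\mathrm{Sing}(F)$, there is also $\lambda\in R^k$, nonzero in each factor of $R$, such that $\sum_i\lambda_i\,\partial_jf_i=0$ for all $j\ge r$. For fixed $\lambda$, put
$$G:=\sum_i\lambda_iV^{d_i-1},\qquad\gamma:=\dim G.$$
These last equations hold with probability $q^{-\gamma(n+1-r)}$.

A general combination of the elements $\lambda_iu^{d_i-3}$ is a unit of $R\otimes\mathbb K$, so $\gamma\ge h$. Given $G$, each $\lambda_i$ lies in a subspace of dimension at most $\gamma$, because $\lambda_iu^{d_i-1}\in G\otimes\mathbb K$. There are at most $q^{E^2}$ subspaces $G$. Since $k\le n+1$, the total probability is at most
$$q^{E^2-hk}\max_{h\le\gamma\le E}q^{\gamma r-\gamma(n+1-k)}\le q^{2E^2-h(n+1)}.\qquad∎$$

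*Proof of Theorem 2.–* Put $J:=\lceil n^{1/5}\rceil$, and let $\mathcal P$ be the set of closed points of degree at most $J$. For $j\le J$, define
$$S_j:=\sum_I\Pr[I\subseteq\mathrm{Sing}(F)],\qquad S_j^*:=\sum_I\prod_{x\in I}\theta_x,$$
where $I$ runs over the subsets of $\mathcal P$ with $j$ elements.

By Lemma 17, the two sums have the same terms except when $r<E$. Note that $E\le J^2$. For given $r<E$, there are at most $q^{r(n+1)}$ choices for the span, and at most $2^Eq^{rE}$ choices for $I$ inside it. Each corresponding term of either sum is at most $q^{2E^2-(r+1)(n+1)}$. Therefore
$$|S_j-S_j^*|\le q^{-n+O(J^4)}\le q^{-n/2}.$$

By (2), $S_J^*\le(6/q)^J/J!\le q^{-J}$. Apply Bonferroni's inequalities to the events $x\in\mathrm{Sing}(F)$, and also to independent events of probabilities $\theta_x$. We obtain
$$\Pr[\mathcal P\cap\mathrm{Sing}(F)=\emptyset]=\prod_{x\in\mathcal P}(1-\theta_x)+O(q^{-J}).$$
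By Theorem 3, the points outside $\mathcal P$ change the left side by $O(q^{-J})$. By (2), they change the product by $O(q^{-J})$. ∎

*Proof of Theorem 1.–* For $k=1$, and also for $k=n+1$, we have $\theta_x=Q^{-n-1}$. The product in Theorem 2 is then the inverse of the zeta function of $\mathbb P^n$ at $n+1$, namely $\prod_{i=1}^{n+1}(1-q^{-i})$. ∎

For $k=n$ and fixed $e$, the number of closed points of degree $e$ is asymptotic to $q^{en}/(e(1-q^{-e}))$. Formula (1) follows by dominated convergence, using (2).

### 5.3 Proof of Theorem 4

Let $d$ be the common degree. If $n\ge n_0$ and $d\le2^{n^{1/5}}$, apply Theorem 3 with $e_0=0$.

Otherwise $n\le n_0+(\log_2d)^5$. Put $a:=\lfloor(d+1)/2\rfloor$. Polynomials of degree at most $2a-1$ have arbitrary jets at any $a$ distinct points. To see this, multiply an affine polynomial by the squares of $a-1$ suitable affine polynomials.

Hence a closed point of degree less than $a$ is singular with probability $\theta_x$. By (2), these points contribute at most $6/q$.

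Every other point is $a$-free in degree $d$. By Corollary 10, these points contribute at most
$$(n+1)\,k\,\big(3(n+k)d\big)^{n+k}q^{-a}.$$
The logarithm of the factor in front of $q^{-a}$ is bounded by a fixed polynomial in $\log d$. So that factor is at most $c\,2^{a-1}\le c\,q^{a-1}$, for an absolute constant $c$. ∎

## 6 Application: the $p$-adic precision of approximate zeros

Let $F$ be a system of $n$ forms in $n+1$ variables with integer coefficients. Let $\zeta\in\mathbb P^n(\overline{\mathbb Q}_p)$ be a zero, written in an affine chart in which its coordinates are integral.

We say that *one $p$-adic digit gives an approximate zero for $\zeta$* if the following holds. For every $z$ with $\|z-\zeta\|_p\le p^{-1}$, the Newton iterates $z_j$ of $z$ are defined and satisfy
$$\|z_j-\zeta\|_p\le p^{-2^j}.$$
This notion measures precision only. The field generated by $\zeta$ may still have large degree.

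*Proof of Corollary 5.–* If $p\mid B$, the reduction $\overline F$ of $F$ modulo $p$ is uniform. If $B\ge wpN$, its law is within $Np/B\le1/w$ of the uniform law in total variation. By Theorem 4, $\mathrm{Sing}(\overline F)$ is empty with probability at least $1-2/w$.

In that case $\overline F$ has $d^n$ simple zeros. By Hensel's lemma, each of them lifts to a unique zero of $F$, defined over an unramified extension of $\mathbb Q_p$. Every zero of $F$ reduces to a zero of $\overline F$, so there are no others.

At each of these zeros the Jacobian determinant is a unit. Taylor's formula then gives $\|z_{j+1}-\zeta\|_p\le\|z_j-\zeta\|_p^2$ whenever $\|z_j-\zeta\|_p<1$. ∎

The same argument applies to the shortest inputs, with Theorem 2 in place of Theorem 4. Take a square system of fixed degree $d\ge3$ with independent uniform coefficients in $\{0,1\}$. As $n\to\infty$, its reduction modulo $2$ is nonsingular with probability tending to the value of (1) at $q=2$, about $0.180$. When this happens, one binary digit gives an approximate zero for each of its $d^n$ zeros.
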